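# Polynomial decay of the one-arm probability in critical percolation on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For critical Bernoulli bond percolation on $\mathbb Z^d$, $d\ge3$, we prove that the origin is connected to distance $N$ with probability at most $CN^{-c}$. We also prove that the correlation length is bounded by a power of $|p-p_c|^{-1}$, and that the brochette percolation theorem holds in every dimension. The proof iterates over scales the decoration of a long path by threads that reach into unexplored territory, which resembles a planar construction of Hilário, Sá and Sanchis. The Kozma–Nitzan gluing inequality takes the place of planarity.

## 1. Results

Let $\mathbb P_p$ be Bernoulli bond percolation on $\mathbb Z^d$, with $d\ge3$ and $0<p<1$. Write $\Lambda_N=[-N,N]^d$ and
$$\pi_p(N)=\mathbb P_p(0\leftrightarrow\partial\Lambda_N),\qquad \theta(p)=\mathbb P_p(0\leftrightarrow\infty),$$
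$$\xi_p=\limsup_{N\to\infty}\frac{-N}{\log \mathbb P_p(0\leftrightarrow\partial\Lambda_N,\ 0\not\leftrightarrow\infty)} .$$
Constants $c,C>0$ depend only on $d$.

### Previous results

A power-law upper bound on $\pi_{p_c}$ is classical in the plane and is known in high dimensions [KNa, FH].

In general dimension, and in particular for $d=3$, even $\theta(p_c)=0$ was proved only in 2026. Kozma and Nitzan [KN] had reduced it to a gluing inequality. That inequality was proved in work released by Anthropic and then by OpenAI; see the expositions [BR, G]. The best rate we know of is $\pi_{p_c}(N)\le\exp(-c\log^*N)$, where $\log^*$ is the iterated logarithm, as reported in [I, §10.1].

Duminil-Copin, Kozma and Tassion [DKT] proved $\xi_p\le\exp(C|p-p_c|^{-2})$. They also showed that a slab of thickness $N$ has critical point at most $p_c+C/\sqrt{\log N}$, and asked for improvements.

Duminil-Copin, Hilário, Kozma and Sidoravicius [DHKS] proved the planar version of Theorem 3 below and asked about dimension three. Slabs are treated in [S].

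### New results

**Theorem 1.** For every $d\ge3$ and $N\ge1$, $\ \pi_{p_c}(N)\le CN^{-c}$.

In particular, the critical two-point function and the tail of the critical cluster volume decay polynomially.

**Theorem 2.** For every $d\ge3$:

1. $\theta(p)\le C(p-p_c)^c$ for $p>p_c$;
2. $p_c(\mathbb Z^2\times[-N,N]^{d-2})\le p_c+CN^{-c}$;
3. $\xi_p\le C|p-p_c|^{-C}$ for $p\ne p_c$.

**Theorem 3 (brochette percolation).** Let $d\ge3$, $\rho\in(0,1]$ and $\eta\in(0,1-p_c]$. Let $\Xi\subset\mathbb Z^{d-1}$ contain each site independently with probability $\rho$. Given $\Xi$, open the edges of the lines $\{x\}\times\mathbb Z$, $x\in\Xi$, with probability $p_c+\eta$, and all other edges with probability $p_c-\Delta$, independently. If $\Delta=\Delta(d,\rho,\eta)>0$ is small enough, then for almost every $\Xi$ the origin percolates with positive probability.

The exponents we obtain are very far from the conjectured ones.

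### The idea

In a construction that resembles ours, Hilário, Sá and Sanchis [HSS] expose a long path in a way that leaves one side unexplored. They attach many threads of length one on that side. The tips of the threads sample fresh randomness, so the path acquires useful decorations whatever its shape.

We expose a long cluster annulus by annulus, so that the outside is always fresh. Our threads are long, and their tips can carry any reasonably likely local pattern. The gluing inequality attaches a thread of length $s$ with probability a power of $\pi_p(s)$, which is too small. If the cluster already carries suitable patterns of size $\sigma$, the cost falls to a power of $\pi_p(s)/\pi_p(\sigma)$. Repeated attempts then decorate the cluster with larger patterns.

If $\pi_p$ decays more slowly than a small power, this iteration brings the cost down to a constant, and renormalisation shows that $p>p_c$. We measure errors by counting clusters rather than vertices, which avoids a loss of $\log N$.

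The use of seeds and dynamic renormalisation goes back to [GM]. Freezing seeds and then applying a gluing inequality is due to [KN].

## 2. Notation and cited tools

We use the supremum norm and write $\Lambda_r(x)=x+\Lambda_r$. An edge belongs to a box if both endpoints do. A *scale* is an integer power of two that is at least $1$. The letters $r,s,S,w,\sigma,R,K$ denote scales. We usually omit $p$.

- $\mathcal C_r(x)$ is the open cluster of $x$ in $\Lambda_r(x)$.
- $\mathcal A_r(x)=\{x\leftrightarrow\partial\Lambda_r(x)\}$, and $\mathcal A_r=\mathcal A_r(0)$.
- $\mathcal F_r$ is the $\sigma$-field generated by the edges of $\Lambda_r$.
- $E_x$ is the translate of an event $E$ by $x$. We call $x$ an *$E$-site* if $E_x$ occurs.
- $\omega_U$ is the restriction of the configuration $\omega$ to an edge set $U$.

**Gluing inequality.** Consider independent bond percolation on a finite graph, with arbitrary edge probabilities in $[0,1]$. Let $\mathcal T$ be a family of vertex sets closed under taking supersets, and let $\mathcal C(x)$ be the cluster of $x$. For any vertex $o$ and nonempty vertex set $Y$,
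$$\mathbb P(o\leftrightarrow Y,\ \mathcal C(o)\in\mathcal T)\ \ge\ \mathbb P(o\leftrightarrow Y)\min_{a\in Y}\mathbb P(\mathcal C(a)\in\mathcal T).\tag{2.1}$$
This is [G, Theorem 2], applied to the indicator that a cluster meets $Y$ and belongs to $\mathcal T$. Edge probabilities $0$ and $1$ are allowed by continuity.

**Concentration.** Let $g=\sum_J\lambda_J\varphi_J$ be a finite convex combination of $[0,1]$-valued functions of independent variables. Suppose that, for each variable, the functions depending on it have total coefficient at most $\varrho$. Then
$$\mathbb P(g\le\mathbb Eg-t)\le e^{-2t^2/\varrho}.\tag{2.2}$$
Indeed, Finner's generalised Hölder inequality [F] and Hoeffding's lemma give
$$\mathbb Ee^{-y(g-\mathbb Eg)/\varrho}\le\prod_J\big(\mathbb Ee^{-y(\varphi_J-\mathbb E\varphi_J)}\big)^{\lambda_J/\varrho}\le e^{y^2/(8\varrho)},$$
and we take $y=4t$. This is a weighted form of the bound in [GLSS].

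**Repeated trials.** Let $(\mathcal G_i)$ be a filtration and $\mathcal S_i,\mathcal W_i\in\mathcal G_i$. If $\mathbb P(\mathcal W_i\mid\mathcal G_{i-1})\ge\lambda\,\mathbb P(\mathcal S_i\mid\mathcal G_{i-1})$ for all $i$, then
$$\mathbb P\Big(\bigcap_{i=1}^k(\mathcal S_i\setminus\mathcal W_i)\,\Big|\,\mathcal G_0\Big)\le(1+\lambda)^{-k},\tag{2.3}$$
because $\min(x,1-\lambda x)\le1/(1+\lambda)$.

**Crossings.** An *$r$-crossing at $z$* is an open cluster of $\Lambda_{2r}(z)$ that meets both $\Lambda_r(z)$ and $\partial\Lambda_{2r}(z)$. The *density* of $r$-crossings with a given property is $r^{-d}$ times the expected number of such crossings at $0$. Let $n(r)$ be the density of all $r$-crossings.

Every $2r$-crossing at $0$ contains an $r$-crossing at a point of $\{-r,r\}^d$. Hence
$$n(2r)\le n(r)\le3^d,\qquad n(r)\ge r^{-d}\pi(2r).\tag{2.4}$$

An event $E$ is *$(w,\delta)$-ubiquitous* if the $w$-crossings containing no $E$-site of $\Lambda_{3w/2}$ have density at most $\delta$.

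## 3. A finite-size criterion

Fix a scale $s$. A triple $(o,z,\mathsf G)$ is *admissible* if $o\notin\Lambda_{6s}(z)$ and $\mathsf G$ is a finite edge set containing the edges of $\Lambda_{6s}(z)$. With connections taken in $\mathsf G$, put
$$\operatorname{Stop}(o,z,\mathsf G)=\{o\leftrightarrow\Lambda_{3s}(z),\ o\not\leftrightarrow\Lambda_{2s}(z)\}.$$
Let $\mathcal G_z$ be generated by the edges not in $\Lambda_{6s}(z)$. Note that $\Lambda_{2s}(z)\subset\Lambda_{3s}(z\pm se_i)$. The set $\Sigma=s\mathbb Z^d\cap\partial\Lambda_{10s}$ is connected under the steps $\pm se_i$ and has at most $L=21^d$ points.

Identify $\mathbb Z^2$ with $\mathbb Z^2\times\{0\}^{d-2}$. For $v\in\mathbb Z^2$, the *block* $\mathsf B_v$ consists of the edges with midpoint in $40sv+[-20s,20s)^d$. Its *core* is $\Lambda_{2s}(40sv)$. Write $\mathsf B_\Gamma=\bigcup_{v\in\Gamma}\mathsf B_v$.

Let $\vartheta_m(\Gamma)$ be the probability that $e_1$ is joined to $\{|v|=m\}$ in site percolation of parameter $0.99$ on $\Gamma\setminus\{0\}$. Then $\vartheta:=\inf_m\vartheta_m(\mathbb Z^2)>0$.

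**Lemma 3.1.** There is $\varepsilon_0=\varepsilon_0(d)\in(0,1)$ with the following property. Suppose $\pi(10s)>\pi(s)/2$ and $\{0,e_1\}\subset\Gamma\subset\mathbb Z^2$. Let $\mathcal H$ be an event such that
$$\mathbb P(\operatorname{Stop}(0,z,\mathsf G)\setminus\mathcal H\mid\mathcal G_z)\le\varepsilon_0\tag{3.1}$$
for all admissible $(0,z,\mathsf G)$ with $|z|\ge10s$ and $\mathsf G\subset\mathsf B_\Gamma$. Then for $m\ge2$,
$$\mathbb P(0\leftrightarrow\partial\Lambda_{ms}\text{ in }\mathsf B_\Gamma)\ge\tfrac14\pi(s)\vartheta_m(\Gamma)-2\mathbb P(\mathcal H)/\varepsilon_0 .$$

*Proof.* Put $\gamma=1/200$. We reveal blocks one at a time. When the revealed set is $I$, call $v\notin I$ *promised* if the conditional probability that $0$ is joined to the core of $v$ in $\mathsf B_{I\cup\{v\}}$ is at least $1-\gamma$. A promised block stays promised when other blocks are revealed.

First reveal $\mathsf B_0$. Suppose $\mathcal A_{10s}$ occurs but $0$ is not joined to the core of $e_1$ in $\mathsf G=\mathsf B_{\{0,e_1\}}$. Then $\operatorname{Stop}(0,z,\mathsf G)$ occurs for some $z\in\Sigma\cup\{ise_1:10\le i\le40\}$. Each of these events implies $\mathcal A_s\in\mathcal G_z$. By (3.1) and Markov's inequality, for small $\varepsilon_0$,
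$$\mathbb P(e_1\text{ is promised})\ge\pi(10s)-\frac{C\varepsilon_0\pi(s)+\mathbb P(\mathcal H)}{\gamma}\ge\frac{\pi(s)}4-\frac{\mathbb P(\mathcal H)}{\varepsilon_0}.$$

On this event, reveal $e_1$, and then keep revealing unrevealed neighbours in $\Gamma$ of successful blocks. A block $v$ is *successful* if, once it is revealed, $0$ is joined to its core by revealed edges and all its unrevealed neighbours in $\Gamma$ are promised.

Let $v'$ be such a neighbour. Apply (3.1) with $\mathsf G=\mathsf B_{I\cup\{v,v'\}}$ at the $40$ points of $s\mathbb Z^d$ leading from the centre of $v$ to that of $v'$. Given the past, the probability of reaching the first core but not the second is at most $40\varepsilon_0+\mathbb P(\mathcal H\mid\text{past})$. By Markov's inequality, $v$ is unsuccessful with conditional probability at most
$$\gamma+4\gamma^{-1}\big(40\varepsilon_0+\mathbb P(\mathcal H\mid\text{past})\big).$$
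For small $\varepsilon_0$, this is at most $0.01$ as long as $\mathbb P(\mathcal H\mid\text{past})\le\varepsilon_0$.

By Doob's inequality, this last condition ever fails with probability at most $\mathbb P(\mathcal H)/\varepsilon_0$. From that time on, declare all blocks successful. The successful blocks then dominate the cluster of $e_1$ in site percolation of parameter $0.99$ on $\Gamma\setminus\{0\}$, and the bound follows. ∎

Call $(p,s)$ *good* if $\pi_p(10s)>\pi_p(s)/2$ and $\mathbb P_p(\operatorname{Stop}(o,z,\mathsf G)\mid\mathcal G_z)<\varepsilon_0$ for all admissible triples and all outside configurations. The main work is to prove the following.

**Theorem 4.** There are $\varepsilon>0$ and $N_0$, depending only on $d$, such that if $N\ge N_0$ and $\pi_p(N)\ge N^{-\varepsilon}$, then $(p,s)$ is good for some scale $s\in[N^{1/20},N]$.

**Proof of Theorem 1.** For fixed $s$, goodness is an open condition on $p$, since up to translation it consists of finitely many strict inequalities between polynomials. By Lemma 3.1 with $\mathcal H=\emptyset$ and $\Gamma=\mathbb Z^2$, it implies $\theta(p)>0$. So no pair $(p_c,s)$ is good, and Theorem 4 gives $\pi_{p_c}(N)<N^{-\varepsilon}$ for $N\ge N_0$. ∎

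## 4. Threads

Fix $\kappa=2^{-d-10}$. For a scale $s\ge1/\kappa$, write $h=\kappa s$. A *thread of length $s$* is an event $D\in\mathcal F_s$ with $D\subset\mathcal A_h$. A *family* $\mathfrak D$ is a set of at most $d2^d$ threads of the same length.

Let $q\in(0,1]$. Let $U$ be a random edge set, independent of $\omega$, with translation-invariant law, and let $\mathbf E_U$ denote averaging over $U$ only. A site $x$ is *rich* if
$$\mathbf E_U\max_{a\in\mathcal C_h(x)}\mathbb P(D_a\mid\omega_U)\ge q\qquad\text{for every }D\in\mathfrak D .$$
It is *poor* if $\mathcal A_h(x)$ occurs and $x$ is not rich. Both properties depend only on the edges of $\Lambda_{2s}(x)$.

A *weight* is the collection $(\chi_y)_{y\in\mathbb Z^d}$ of translates of one nonnegative function of $\omega$. Write $\chi(X)=\sum_{y\in X}\chi_y$.

**Definition.** A family $\mathfrak D$ is *$(q,\delta)$-attachable* if one can choose $U$, and a weight with $\mathbb E\chi_0\le\delta$, so that $\chi(\mathcal C_h(x))\ge1$ for every poor site $x$.

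In Lemmas 4.1–4.3, $\mathfrak D$ has length $s$ and is $(q,\delta)$-attachable.

**Lemma 4.1 (attaching one thread).** Let $o$ be a vertex, $X$ a vertex set, and $\mathsf G$ a finite edge set containing the edges of every $\Lambda_{2s}(x)$, $x\in X$. Clusters $\mathcal C(\cdot)$ are taken in $\mathsf G$. Assume that:

- $\mathsf O\subset\mathsf G$ contains no edge of any $\Lambda_h(x)$, $x\in X$;
- $\mathcal T$ is a family of vertex sets, closed under supersets and determined by $\omega_{\mathsf O}$;
- each $x\in X$ has a thread $D^x\in\mathfrak D$ with $D^x_a\subset\{\mathcal C(a)\in\mathcal T\}$ for all $a\in\Lambda_h(x)$;
- $\mathcal G$ is generated by a set of edges lying neither in $\mathsf O$ nor in any $\Lambda_{2s}(x)$, $x\in X$.

Let $\mathcal S$ be the event that $o$ is joined in $\mathsf G\setminus\mathsf O$ to a rich site of $X$. Then
$$\mathbb P(\mathcal C(o)\in\mathcal T\mid\mathcal G)\ge\tfrac{q^3}{32}\,\mathbb P(\mathcal S\mid\mathcal G).\tag{4.1}$$
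If $\mathsf O=\emptyset$, then also
$$\mathbb P(\mathcal S,\ \mathcal C(o)\notin\mathcal T\mid\mathcal G)\le2\sqrt{1-q}.\tag{4.2}$$

*Proof.* Let $W$ be the set of pairs $(x,a)$ such that $x\in X$ is joined to $o$ in $\mathsf G\setminus\mathsf O$ and $a\in\mathcal C_h(x)$. It does not depend on $\omega_{\mathsf O}$. With $\max\emptyset=0$, set
$$Z=\max_W\mathbb P(D^x_a\mid\omega_U),\qquad Z'=\max_W\mathbb P(D_a^x\mid\omega_{U\cup\mathsf O}).$$

On $\mathcal S$ we have $\mathbf E_UZ\ge q$. Hence $\mathbb P(Z\ge q/2\mid\mathcal G)\ge\frac q2\mathbb P(\mathcal S\mid\mathcal G)$.

Given $U$ and all edges outside $\mathsf O\setminus U$, both $W$ and $Z$ are determined, and the conditional mean of $Z'$ is at least $Z$. Hence $\mathbb P(Z'\ge q/4\mid\mathcal G)\ge\frac{q^2}8\mathbb P(\mathcal S\mid\mathcal G)$.

Now condition instead on $\mathcal G$, $U$ and $\omega_{U\cup\mathsf O}$. This gives a product measure under which $\mathcal T$ is deterministic. Let $Y$ be the set of vertices $a$ for which $\mathcal C(a)\in\mathcal T$ has conditional probability at least $q/4$. The events $D_a^x$ do not involve the edges generating $\mathcal G$, so $Z'\ge q/4$ implies $o\leftrightarrow Y$. Thus (2.1) gives (4.1).

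For (4.2), put $\gamma=\sqrt{1-q}$. On $\mathcal S$, the probability over $U$ that $Z<1-\gamma$ is at most $\gamma$. Applying (2.1) as before, with threshold $1-\gamma$, gives $\mathbb P(Z\ge1-\gamma,\ \mathcal C(o)\notin\mathcal T\mid\mathcal G)\le\gamma$. ∎

Let $\mathfrak F_s$ be the family of events $\{0\leftrightarrow F\text{ in }\Lambda_s\}$, where $F$ ranges over the $d2^d$ images of $\{s\}\times[0,s]^{d-1}$ under the symmetries of the cube. Their union is $\mathcal A_s$.

**Lemma 4.2 (steering).** Let $\mathfrak D=\mathfrak F_s$ and let $(o,z,\mathsf G)$ be admissible. Take connections in $\mathsf G$, and let $\mathcal P$ be the event that $o$ is joined to a poor site of $\Lambda_{4s}(z)$. Then
$$\mathbb P(o\leftrightarrow\Lambda_{2s}(z)\mid\mathcal G_z)\ge\big(\tfrac{q^3}{32}\big)^{2d}\,\mathbb P(o\leftrightarrow\Lambda_{3s}(z)\mid\mathcal G_z)-2d\,\mathbb P(\mathcal P\mid\mathcal G_z),\tag{4.3}$$
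$$\mathbb P(\operatorname{Stop}(o,z,\mathsf G)\setminus\mathcal P\mid\mathcal G_z)\le4d\sqrt{1-q}.\tag{4.4}$$

*Proof.* Take $z=0$. Consider a box $X=\prod_j[-b_j,b_j]$ with all $b_j\ge s$. A step in direction $i$ produces the box $X'$ with half-sides
$$b_i'=\max(b_i-s,s)+h,\qquad b'_j=b_j+h\quad(j\ne i).$$
For $x\in X$, choose $F$ perpendicular to $e_i$, with each coordinate of sign opposite to that of $x$. Then $a+F\subset X'$ for all $a\in\Lambda_h(x)$. So Lemma 4.1 applies with $\mathsf O=\emptyset$ and with $\mathcal T$ the sets meeting $X'$.

Start from $\Lambda_{3s}$ and take two steps in each direction. Since $2dh\le s$, all the boxes lie in $\Lambda_{4s}$ and the last lies in $\Lambda_{2s}$. Outside $\mathcal P$, every site of these boxes that is joined to $o$ is rich. Apply (4.1) or (4.2) at each of the $2d$ steps. ∎

**Lemma 4.3 (decorating a crossing).** Let $S\ge32s$ and
$$\delta'=Cn(S/16)\exp(-cq^3S/s)+C\delta .$$

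(a) If some $D\in\mathfrak D$ implies $|\mathcal C_s(0)|\ge V$, then the $S$-crossings with fewer than $V$ vertices have density at most $\delta'$.

(b) Let $E\in\mathcal F_{s/64}$. Suppose that for each $u\in\{\pm e_1,\dots,\pm e_d\}$, some $D^u\in\mathfrak D$ implies that $\mathcal C_s(0)$ contains an $E$-site $y$ with $y\cdot u\ge s/16$. Then $E$ is $(S,\delta')$-ubiquitous.

*Proof.* The expected number of $S$-crossings at $0$ with weight at least $1$ is at most $|\Lambda_{2S}|\delta$. It remains to count those of weight less than $1$.

Call a cluster of $\Lambda_{5S/4}$ a *source* if it meets $\Lambda_S$ and $\partial\Lambda_{5S/4}$. Every $S$-crossing at $0$ contains a source. Every source contains an $S/16$-crossing at a point of $(S/16)\mathbb Z^d\cap\Lambda_S$. So the expected number of sources is at most $CS^dn(S/16)$.

Condition on $\mathcal F_{5S/4}$ and fix a vertex $o$ of a source. Put $k=S/(32s)$ and $\ell_i=5S/4+8is$ for $0\le i\le k$. For $i\ge1$, apply (4.1) with $\mathsf G$ the edges of $\Lambda_{\ell_i}$, with $\mathcal G=\mathcal F_{\ell_{i-1}}$, and with $X=\partial\Lambda_\ell$, where $\ell=\ell_i-4s$.

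- In case (a), $\mathsf O=\emptyset$ and $\mathcal T$ consists of the sets with at least $V$ vertices.
- In case (b), $\mathsf O$ consists of the edges of $\mathsf G$ not in $\Lambda_{\ell+h}$. The family $\mathcal T$ consists of the sets containing an $E$-site $y$ with $\Lambda_{s/64}(y)\subset\Lambda_{\ell_i}\setminus\Lambda_{\ell+h}$. For $x\in X$, take $D^x=D^u$ with $x\cdot u=\ell$.

Let $\mathcal S_i$ and $\mathcal W_i=\{\mathcal C(o)\in\mathcal T\}$ be the resulting events. Both lie in $\mathcal F_{\ell_i}$.

Suppose the cluster of $o$ in $\Lambda_{2S}$ is an $S$-crossing of weight less than $1$ that lacks the required property. Follow an open path from $o$ to $\partial\Lambda_{2S}$. Its first vertex on each sphere $X$ is rich, so $\mathcal S_i\setminus\mathcal W_i$ occurs for every $i$. By (2.3), this has conditional probability at most $(1+q^3/32)^{-k}$. Sum over the sources. ∎

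The next lemma goes from ubiquitous events back to attachable threads. For a thread $D$ and a scale $\sigma\le h$, define
$$f_\sigma^D=\frac1{|\Lambda_\sigma|}\sum_{u\in\Lambda_\sigma}\mathbb P(D\mid\omega_{\Lambda_{2\sigma}(u)}).$$
This function is $\mathcal F_{3\sigma}$-measurable and vanishes outside $\mathcal A_\sigma$.

**Lemma 4.4.** Let $4\le\sigma\le w$, $0<3t<q\le1$ and $\Theta\ge1$. Let $\mathfrak D$ have length $s$, with $h/w\ge40\cdot6^d\,\Theta t^{-4}$. If $\{f_\sigma^D\ge q\}$ is $(w,\delta)$-ubiquitous for every $D\in\mathfrak D$, then $\mathfrak D$ is $(q-3t,\delta')$-attachable, where
$$\delta'=C\delta+Cn(\sigma/4)e^{-\Theta}.$$

*Proof.* Put $\varrho=t^2/(6^d\Theta)$. Declare each vertex a *centre* independently with probability $\varrho/|\Lambda_\sigma|$. Let $U$ be the union of the edge sets of the boxes $\Lambda_{2\sigma}(u)$ over all centres $u$. A given edge lies in $U$ with probability at most $2^d\varrho$. A given box of radius $4\sigma$ contains an edge of $U$ with probability at most $6^d\varrho\le t$.

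*Step 1: stable sites.* Fix $D\in\mathfrak D$ and put $E=\{f_\sigma^D\ge q\}$. Call $a$ *stable* if
$$g_a:=\frac1{|\Lambda_\sigma|}\sum_{u\in\Lambda_\sigma(a)}\mathbf E_U\,\mathbb P(D_a\mid\omega_{U\cup\Lambda_{2\sigma}(u)})\ \ge\ q-2t .$$

Condition on the edges of $\Lambda_{4\sigma}(z)$. This determines the $\sigma/4$-crossings at $z$ and their $E$-sites. Choose one $E$-site $a$ in each such crossing that has one.

Considering only those $U$ that miss $\Lambda_{4\sigma}(z)$, we see that the conditional mean of $g_a$ is at least $(1-t)q\ge q-t$. As a function of the remaining edges, $g_a$ satisfies the hypothesis of (2.2) with parameter $2^d\varrho$. So $a$ is unstable with conditional probability at most $e^{-\Theta}$.

Every $E$-site of $\Lambda_{3w/2}$ lies in a $\sigma/4$-crossing at a point of $(\sigma/4)\mathbb Z^d\cap\Lambda_{3w/2}$, and this crossing lies in $\Lambda_{2w}$. There are at most $C(w/\sigma)^d$ such points. Hence the $w$-crossings with no stable site have density at most $\delta+Cn(\sigma/4)e^{-\Theta}$.

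*Step 2: the weight.* Call a $w$-crossing *bad* if, for some $D\in\mathfrak D$, it has no stable site. For every $z\in\mathbb Z^d$ and every bad $w$-crossing at $z$, put mass $w^{-d}$ on the lexicographically first vertex of the crossing. Let $\chi_y$ be the total mass at $y$. By translation invariance, $\mathbb E\chi_0$ equals the density of bad crossings, which is at most $\delta'$.

*Step 3: richness.* Suppose that $\mathcal A_h(x)$ occurs and $\chi(\mathcal C_h(x))<1$. Put $k=\lfloor h/(20w)\rfloor$, and choose $x_j\in\mathcal C_h(x)$ with $|x_j-x|=10jw$ for $1\le j\le k$.

For each $z\in\Lambda_w(x_j)$, the site $x_j$ lies in a $w$-crossing at $z$ contained in $\mathcal C_h(x)$. There are more than $w^d$ choices of $z$, so one of these crossings is not bad. For any given $D$, we thus obtain stable sites $a_j\in\mathcal C_h(x)\cap\Lambda_{3w}(x_j)$. The boxes $\Lambda_\sigma(a_j)$ are disjoint.

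Let $J_j$ be the number of centres in $\Lambda_\sigma(a_j)$. Then $J=\sum_jJ_j$ has mean $k\varrho$ and variance at most $k\varrho$. Given that $u$ is a centre, $U$ has the law of $U\cup\Lambda_{2\sigma}(u)$. With $Z=\max_j\mathbb P(D_{a_j}\mid\omega_U)$, it follows that
$$k\varrho(q-2t)\le\varrho\sum_jg_{a_j}=\mathbf E_U\sum_jJ_j\,\mathbb P(D_{a_j}\mid\omega_U)\le\mathbf E_U[JZ]\le k\varrho\,\mathbf E_UZ+\sqrt{k\varrho}.$$
Since $k\varrho\ge t^{-2}$, we get $\mathbf E_UZ\ge q-3t$. So $x$ is rich with threshold $q-3t$. ∎

## 5. Iterating the decoration

In Sections 5 and 6 we assume $\pi(N)\ge N^{-\varepsilon}$, with $\varepsilon\le1$ and $N$ large. Counting paths shows that $p\ge1/(2d)$, so $\pi(1)\ge1/(2d)$. Put $\alpha=100(d+3)$.

**Lemma 5.1.** There is a scale $R\in[N^{1/20},N^{1/10}]$ such that, for every scale $r\le R^5$ and $\lambda=\max(r/R,R/r)$,
$$\lambda^{-\alpha\varepsilon}\le\frac{\pi(r)}{\pi(R)}\le\lambda^{\alpha\varepsilon},\qquad\lambda^{-\alpha}\le\frac{n(r)}{n(R)}\le\lambda^{\alpha}.\tag{5.1}$$

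*Proof.* For $1\le2^j\le N/2$, put $g(j)=-\varepsilon^{-1}\log_2\pi(2^j)-\log_2n(2^j)$. By (2.4), both summands are nondecreasing, and the total increase of $g$ is at most $(d+3)\log_2N$.

Consider the integer intervals over which $g$ increases by more than $\alpha$ times their length. Some subfamily has the same union and covers each point at most twice. The union therefore contains at most $4(d+3)\alpha^{-1}\log_2N=\frac1{25}\log_2N$ integers. Take $R=2^j$ in the stated range, with $j$ outside this union. ∎

Write $\pi_*=\pi(R)$ and $n_*=n(R)$. We fix the remaining constants in the following order. All depend only on $d$.

1. $t_0=(\varepsilon_0/(16d))^2$ and $\varepsilon_1=\frac12(t_0/4)^{d2^d}$.
2. $M$ is a positive multiple of $6$ with $(\vartheta/10)^{6/M}\ge1-\varepsilon_1$.
3. $j_1=14dL+2$, $\ b=3j_1+7$, $\ \beta=24\alpha Mb$ and $j_2=j_1+\beta+3$.
4. $A=8j_2$ and $B=MA$.
5. $K_0$ is a scale large enough for the estimates below.
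6. $\varepsilon$ satisfies $\alpha\varepsilon AB\le\frac12$ and $K_0^{-3A\alpha\varepsilon}\ge1-\varepsilon_1$.
7. $N_0$ is large.

From now on $K_0\le K\le R^{1/B}$. By (5.1),
$$K^{-1/2}\pi_*\le\pi(r)\le K^{1/2}\pi_*\qquad\text{for all scales }r\in[RK^{-AB},RK^{4B}].\tag{5.2}$$
Every ratio $n(r)/n_*$ used below is bounded above and below by fixed powers of $K$. Exponentially small errors absorb these powers once $K_0$ is large.

**Proposition 5.2.** The following two statements hold for every scale $K\in[K_0,R^{1/B}]$.

**G(K).** Let $s\ge1/\kappa$, $\ RK^{-B}\le s\le RK^{3B}$ and $1\le j\le A-2$. Every family of threads of length $s$, each of probability at least $\pi_*K^{-j}$, is $(K^{-j-1},e^{-K^2}n_*)$-attachable.

**H(K).** Let $r$ be a scale with $RK^{-B}\le r\le RK^B$, and put $w=rK^A$. Every $E\in\mathcal F_{3r}$ with $\mathbb P(E\cap\mathcal A_w)\ge\pi_*/K$ is $(w,e^{-K}n_*)$-ubiquitous.

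The proposition follows by downward induction on $K$ from Lemmas 5.3 and 5.5.

**Lemma 5.3.** If $RK^{-AB}<4$, then G(K) holds. Otherwise $K^A\le R^{1/B}$, and H($K^A$) implies G(K).

*Proof.* In the first case, $\pi_*\ge\pi(1)R^{-\alpha\varepsilon}\ge1/K$. Each thread then has probability at least $K^{-j-1}$. With $U=\emptyset$ every site is rich, so we may take $\chi=0$.

In the second case, put
$$\sigma=RK^{-AB},\qquad w=\sigma K^{A^2},\qquad q=2K^{-j-1}.$$
Then $h/w\ge\kappa K^{AB-A^2-B}\ge K^{5A}$.

Let $D$ belong to the family and put $E=\{f_\sigma^D\ge q\}$. Outside $E$, at least half of the terms $\mathbb P(D\mid\omega_{\Lambda_{2\sigma}(u)})$, $u\in\Lambda_\sigma$, are at most $2q$. Each term vanishes outside $\mathcal A_\sigma$, so
$$\mathbb P\big(D,\ \mathbb P(D\mid\omega_{\Lambda_{2\sigma}(u)})\le2q\big)\le2q\,\pi(\sigma).$$
Averaging over $u$ and using (5.2) gives $\mathbb P(D\setminus E)\le4q\pi(\sigma)\le\mathbb P(D)/2$.

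Since $D\subset\mathcal A_w$, we obtain $\mathbb P(E\cap\mathcal A_w)\ge\pi_*K^{-A}$. By H($K^A$) with $r=\sigma$, the event $E$ is $(w,e^{-K^A}n_*)$-ubiquitous. Apply Lemma 4.4 with $t=K^{-j-1}/3$ and $\Theta=K^3$. ∎

**Lemma 5.4 (volumes).** Assume G(K). Let $s$ be as in G(K), and let $j$ be an integer with $1\le j\le A/4$.

(a) If $\mathbb P(\mathcal A_{\kappa s},\,|\mathcal C_s(0)|\ge V)\ge\pi_*K^{-j}$, then the $sK^{3j+6}$-crossings with fewer than $V$ vertices have density at most $Ce^{-K^2}n_*$.

(b) For $V=K\pi_*/n(sK^{3j+6})$, we have $\mathbb P(\mathcal A_{\kappa s},\,|\mathcal C_s(0)|\ge V)\le\pi_*K^{-j}$.

(c) If $s\le S\le RK^{3B}/4$ and $\chi$ is a weight with $\mathbb E\chi_0\le e^{-K/2}n_*$, then
$$\mathbb P\big(\mathcal A_s,\ \chi(\mathcal C_S(0))\ge1\big)\le\pi_*K^{1-A/4}.$$

*Proof.* (a) Apply G(K) to the thread $\mathcal A_{\kappa s}\cap\{|\mathcal C_s(0)|\ge V\}$, and then Lemma 4.3(a).

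(b) Suppose not, and put $S=sK^{3j+6}$. By (a), the $S$-crossings with at least $V$ vertices have density at least $n(S)/2$. Every vertex $x$ of an $S$-crossing satisfies $\mathcal A_{S/2}(x)$. Therefore
$$\tfrac12K\pi_*S^d=\tfrac12Vn(S)S^d\le|\Lambda_{2S}|\,\pi(S/2)\le5^dS^dK^{1/2}\pi_*,$$
which is false for $K\ge K_0$.

(c) On the event in question, let $r\ge s$ be the smallest scale with $\chi(\mathcal C_r(0))\ge1$. Then $\mathcal A_{r/2}$ occurs, because either $r=s$ or $\mathcal C_r(0)\ne\mathcal C_{r/2}(0)$.

Fix $r$. Part (b), with length $4r$ and $j=A/4$, gives a number $V\le K^{1+4\alpha B}\pi_*/n_*$ such that
$$\mathbb P(\mathcal A_{r/2},\ |\mathcal C_{4r}(0)|\ge V)\le\pi_*K^{-A/4}.$$
By translation invariance,
$$\mathbb E\big[\chi(\mathcal C_r(0));\,|\mathcal C_{4r}(0)|<V\big]=\mathbb E\big[\chi_0\cdot\#\{x:0\in\mathcal C_r(x),\ |\mathcal C_{4r}(x)|<V\}\big].$$
Every $x$ counted on the right lies in $\mathcal C_{2r}(0)$, and $\mathcal C_{2r}(0)\subset\mathcal C_{4r}(x)$. So the right side is at most $V\,\mathbb E\chi_0\le\pi_*K^{-A/4}$. Apply Markov's inequality and sum over the at most $4B\log_2K$ values of $r$. ∎

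**Lemma 5.5.** G(K) implies H(K).

*Proof.* Let $r,w,E$ be as in H(K). We construct, in every direction, a thread whose tip is an $E$-site.

*Step 1: choosing the length.* By (5.1), $n$ decreases by a factor at most $K^{3\alpha B}$ over $[r,rK^{A/2}]$. This interval contains at least $A/(8b)$ consecutive intervals of ratio $K^{2b}$. So there is a scale $s$ with $[sK^{-b},sK^b]\subset[r,rK^{A/2}]$ and
$$n(sK^{-b})\le K^{\beta}n(sK^b).\tag{5.3}$$
Note that $E\in\mathcal F_s$. Fix $u\in\{\pm e_1,\dots,\pm e_d\}$.

*Step 2: an arm behind the $E$-site.* Let $\mathcal B=\{0\leftrightarrow\Lambda_{2s}(-10su)\text{ in }\Lambda_{16s}\}$. Each thread of $\mathfrak F_s$ has probability at least $\pi(s)/(d2^d)\ge\pi_*/K$. By G(K), the family $\mathfrak F_s$ is $(K^{-2},e^{-K^2}n_*)$-attachable. Let $\chi$ be its weight.

Since $w\ge10s$, some $z\in\Sigma$ satisfies
$$\mathbb P(E,\ 0\leftrightarrow\Lambda_{2s}(z)\text{ in }\Lambda_{16s})\ge\pi_*/(LK).$$
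Walk in $\Sigma$ from $z$ to $-10su$ in at most $L$ steps. At each new point $z'$, apply (4.3) with $o=0$ and $\mathsf G$ the edges of $\Lambda_{16s}$, and integrate over $E\in\mathcal G_{z'}$.

The event $\mathcal P$ always implies $\mathcal A_s$ and $\chi(\mathcal C_{16s}(0))\ge1$. So Lemma 5.4(c) gives
$$\mathbb P(E\cap\mathcal B)\ge K^{-14dL}\frac{\pi_*}{LK}-2dL\pi_*K^{1-A/4}\ge2\pi_*K^{-j_1}.$$

*Step 3: counting these clusters.* Put $V=K\pi_*/n(sK^b)$. Lemma 5.4(b), with length $64s$ and $j=j_1$, gives
$$\mathbb P(E\cap\mathcal B,\ |\mathcal C_{64s}(0)|<V)\ge\pi_*K^{-j_1}.$$
Call a cluster of $\Lambda_{32s}$ *useful* if it contains an $E$-site of $\Lambda_s$ and meets $\Lambda_{3s}(-10su)$. If the last event occurs at $y\in\Lambda_s$, then $y$ lies in a useful cluster with fewer than $V$ vertices. So the expected number of useful clusters is at least
$$s^d\pi_*K^{-j_1}/V=s^dK^{-j_1-1}n(sK^b).\tag{5.4}$$
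Each useful cluster contains an $s$-crossing at one of the $7^d$ points of $s\mathbb Z^d\cap\Lambda_{3s}(-10su)$. That crossing lies in $\Lambda_{5s}(-10su)$.

*Step 4: these crossings are large.* Put $s'=sK^{-9}$ and $v=\pi_*/(Kn(sK^{-b}))$. A site $x\in\Lambda_{s'/4}$ with $\mathcal A_{s'}(x)$ and $|\mathcal C_{s'}(x)|<v$ lies in an $s'/4$-crossing at $0$ with fewer than $v$ vertices. Hence
$$\mathbb P(\mathcal A_{s'},\ |\mathcal C_{s'}(0)|<v)\le v\,n(s'/4)\le\pi_*/K .$$
By (5.2), it follows that $\mathbb P(\mathcal A_{s'},\,|\mathcal C_{s'}(0)|\ge v)\ge\pi_*/K$. Lemma 5.4(a) with $j=1$ now shows that the $s$-crossings with fewer than $v$ vertices have density at most $Ce^{-K^2}n_*$. Discarding the useful clusters whose crossing from Step 3 is this small removes at most half of the quantity (5.4).

Consider the sites $a\in\Lambda_{5s}(-10su)$ that are joined in $\Lambda_{32s}$ to an $E$-site of $\Lambda_s$. By (5.3), their expected number is at least
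$$\tfrac12\,v\,s^dK^{-j_1-1}n(sK^b)\ge\tfrac12s^d\pi_*K^{-j_1-2-\beta}.$$

*Step 5: attaching the threads.* Each such $a$ is a $D^u$-site for the following thread of length $64s$:
$$D^u=\{\mathcal C_{64s}(0)\text{ contains an }E\text{-site }y\in\Lambda_{16s}\text{ with }y\cdot u\ge4s\}.$$
By translation invariance, $\mathbb P(D^u)\ge\pi_*K^{-j_2}$. By G(K), the family $(D^u)_u$ is $(K^{-j_2-1},e^{-K^2}n_*)$-attachable.

Apply Lemma 4.3(b) with $S=w$. Since $w/s\ge K^{A/2}\ge K^{3j_2+6}$, the resulting error is at most
$$Cn(w/16)e^{-cK^3}+Ce^{-K^2}n_*\le e^{-K}n_*.\qquad∎$$

## 6. Proof of Theorem 4

Call $K$ *flat* if some scale $r\in[R,RK^B]$ satisfies
$$\pi(rK^{3A})\ge(1-\varepsilon_1)\pi(r).$$
By (5.1) and the choice of $\varepsilon$, the scale $K_0$ is flat, with $r=R$.

Suppose that $K\in[K_0,R^{1/B}]$ is flat, and put $s=rK^{2A}$. Then $\pi(10s)>\pi(s)/2$.

**Claim 1.** The family $\mathfrak F_s$ is $(1-4t_0,\,e^{-K/2}n_*)$-attachable.

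We have $\mathbb P(\mathcal A_r\setminus\mathcal A_s)\le\varepsilon_1\pi(r)$. So with probability at least $\pi(r)/2$,
$$\mathbb P(\mathcal A_s\mid\mathcal F_r)\ge1-2\varepsilon_1 .$$
When this holds, the Harris inequality for the conditional product measure shows that some $D\in\mathfrak F_s$ satisfies
$$\mathbb P(D\mid\mathcal F_r)\ge1-(2\varepsilon_1)^{1/(d2^d)}=1-t_0/4.\tag{6.1}$$
By symmetry, for each fixed $D\in\mathfrak F_s$, (6.1) holds with probability at least $c\pi(r)$.

Put $E=\{f_r^D\ge1-t_0\}$. Since $\mathbb E[f_r^D\mid\mathcal F_r]=\mathbb P(D\mid\mathcal F_r)$, Markov's inequality gives $\mathbb P(E\cap D\mid\mathcal F_r)\ge1/2$ on the event (6.1). Hence $\mathbb P(E\cap\mathcal A_{rK^A})\ge c\pi(r)\ge\pi_*/K$.

By H(K), the event $E$ is $(rK^A,e^{-K}n_*)$-ubiquitous. Lemma 4.4, with $\sigma=r$, $q=1-t_0$, $t=t_0$ and $\Theta=K$, proves the claim.

Let $\chi$ be the weight given by Claim 1. By (4.4) and the choice of $t_0$, every admissible triple satisfies
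$$\mathbb P(\operatorname{Stop}(o,z,\mathsf G)\setminus\mathcal P\mid\mathcal G_z)\le\varepsilon_0/2.\tag{6.2}$$

**Claim 2.** The scale $K^2$ is flat.

Put
$$m=RK^{2B}/s,\qquad\Gamma=[-m,m]^2,\qquad\mathcal H=\mathcal A_s\cap\{\chi(\mathcal C_{64ms}(0))\ge1\}.$$
For the triples considered in Lemma 3.1 we have $\mathcal P\subset\mathcal H$, so (6.2) implies (3.1). Lemma 5.4(c) gives $\mathbb P(\mathcal H)\le\pi_*K^{1-A/4}$. By Lemma 3.1 and (5.2),
$$\pi(RK^{2B})\ge\frac\vartheta4\pi(s)-\frac{2\pi_*K^{1-A/4}}{\varepsilon_0}\ge\frac{\vartheta}{10}\pi(r)\ge\frac\vartheta{10}\pi(RK^B).$$
Split $[RK^B,RK^{2B}]$ into $M/6$ intervals of ratio $K^{6A}$. By the choice of $M$, one of them, say $[r',r'K^{6A}]$, satisfies $\pi(r'K^{6A})\ge(1-\varepsilon_1)\pi(r')$. This proves the claim.

**Conclusion.** For large $N$ we have $K_0\le(\log N)^2$ and $(\log N)^4\le R^{1/B}$. Starting from $K_0$ and squaring repeatedly, we reach a flat $K\in[(\log N)^2,(\log N)^4]$. The associated $s$ lies in $[R,R^3]\subset[N^{1/20},N]$.

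By Claim 1, the probability that $\Lambda_{4s}(z)$ contains any poor site is at most
$$\mathbb E\chi(\Lambda_{5s}(z))\le CN^de^{-(\log N)^2/2}<\varepsilon_0/2 .$$
This event depends only on the edges of $\Lambda_{6s}(z)$, so it is independent of $\mathcal G_z$. Together with (6.2), this shows that $(p,s)$ is good. ∎

## 7. Proofs of Theorems 2 and 3

We use three facts from [DT]. For $0\in X\subset\Lambda_N$, put
$$\varphi_p(X)=p\sum_{x\in X,\ y\notin X,\ x\sim y}\mathbb P_p(0\leftrightarrow x\text{ in }X).$$
Then
$$\pi_p(k(N+1))\le\varphi_p(X)^{k-1},\qquad\frac{d}{dp}\pi_p(N)\ge4\big(1-\pi_p(N)\big)\inf_X\varphi_p(X),\qquad\theta(p)\ge p-p_c .$$

By the third fact, Theorem 4 applies at $p=p_c+\Delta$ with $N=\max(N_0,\lceil\Delta^{-1/\varepsilon}\rceil)$. So $(p_c+\Delta,s)$ is good for some $s$ with $\Delta^{-1/(20\varepsilon)}\le s\le C\Delta^{-1/\varepsilon}$. For this $s$ and every $\Gamma\supset\{0,e_1\}$, Lemma 3.1 gives
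$$\mathbb P_{p_c+\Delta}(0\leftrightarrow\infty\text{ in }\mathsf B_\Gamma)\ge\tfrac14\Delta\,\inf_m\vartheta_m(\Gamma).\tag{7.1}$$

### Proof of Theorem 2

(1) The standard monotone coupling gives $\theta(p_c+\Delta)\le\pi_{p_c}(N)+CN^d\Delta$. Take $N=\lceil\Delta^{-1/(2d)}\rceil$ and use Theorem 1.

(2) Use (7.1) with $\Gamma=\mathbb Z^2$, noting that $\mathsf B_{\mathbb Z^2}$ lies in $\mathbb Z^2\times[-20s,20s]^{d-2}$.

(3) First let $p=p_c-\Delta$. If $\varphi_p(X)\ge1/2$ for all $0\in X\subset\Lambda_N$, then integrating the second fact gives $\pi_{p_c}(N)\ge1-e^{-2\Delta}$. By Theorem 1, this is false for some $N\le C\Delta^{-C}$. The first fact then gives $\xi_p\le C\Delta^{-C}$.

Now let $p=p_c+\Delta$, with $s$ as in (7.1), and put $H_i=\{x_d\le50si\}$. Let $\mathcal S_i$ be the event that $0$ is joined to the hyperplane $\{x_d=50si-25s\}$. Let $\mathcal W_i$ be the event that the cluster of $0$ in $H_i$ is infinite.

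Condition on the edges of $H_{i-1}$. By (7.1), each vertex of the hyperplane has an infinite cluster in $H_i$ with conditional probability at least $c\Delta$. Apply (2.1) with $Y$ a finite part of the hyperplane and $\mathcal T$ the sets with at least $V$ vertices. Let the finite graph increase to $H_i$, then let $V\to\infty$, and then let $Y$ increase to the whole hyperplane. This gives the hypothesis of (2.3) with $\lambda=c\Delta$. By symmetry,
$$\mathbb P_p(0\leftrightarrow\partial\Lambda_N,\ 0\not\leftrightarrow\infty)\le2d\,(1+c\Delta)^{-\lfloor N/(50s)\rfloor}.$$
Hence $\xi_p\le Cs/\Delta\le C\Delta^{-C}$. ∎

### Proof of Theorem 3

As in [DHKS], we combine a quantitative Aizenman–Grimmett comparison [AG] with a near-critical length bound. By monotonicity, assume $\eta\le1/4$. Let $\ell$ be a large integer.

*Step 1: moving a pivotal edge.* Consider a product measure with all parameters in $[p_c/2,3/4]$. Let $\operatorname{Piv}(e)$ be the probability that $e$ is pivotal for $\{0\leftrightarrow\partial\Lambda_{N+3\ell}\}$. We claim that $\operatorname{Piv}(e)\le C\operatorname{Piv}(f)$ whenever $e,f$ are edges of $\Lambda_{N+2\ell}$ with a common endpoint $x$.

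Put $Q=\Lambda_1(x)$ and suppose $e$ is pivotal. Take a self-avoiding path from $0$ to $\partial\Lambda_{N+3\ell}$ that is open apart from $e$. Let $a\ne a'$ be its first and last vertices in $Q$. Close all edges touching $Q$, except those of the path before $a$ and after $a'$.

Since $Q$ is $2$-connected, it contains a self-avoiding path from $a$ to $a'$ through $f$. Open this path. Now $f$ is pivotal, and only boundedly many edges have changed. This proves the claim.

Iterating, there is $C_1=C_1(d)>0$ such that $\operatorname{Piv}(e)\le e^{C_1\ell}\operatorname{Piv}(f)$ whenever $e$ is in $\Lambda_N$ and the midpoints of $e$ and $f$ are within distance $\ell$.

*Step 2: spreading the enhancement.* Put $\Delta=e^{-(C_1+1)\ell}$, and let $\mathbb P^\Xi$ be the measure in the theorem. Call an edge $e$ *near* if some enhanced edge $f(e)$ lies within distance $\ell$ of it.

Treat the near, non-enhanced edges $e$ of $\Lambda_N$ one at a time. Raise the parameter of $e$ linearly by $2\Delta$, while lowering that of $f(e)$ linearly by $2e^{-\ell}$. By Russo's formula and Step 1, this does not increase the probability of $\{0\leftrightarrow\partial\Lambda_{N+3\ell}\}$.

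Each enhanced edge loses at most $C\ell^de^{-\ell}\le\eta-\Delta$ in total. So all near edges of $\Lambda_N$ end with parameter at least $p_c+\Delta$. Therefore
$$\mathbb P^\Xi(0\leftrightarrow\partial\Lambda_{N+3\ell})\ge(p_c/2)^{3\ell}\;\mathbb P_{p_c+\Delta}(0\leftrightarrow\partial\Lambda_N\text{ through near edges}).\tag{7.2}$$

*Step 3: renormalisation.* Take $s$ as in (7.1), so that $\ell\le s\le e^{C\ell}$. Let $\Gamma$ be the set of $v\in\mathbb Z^2$ for which every edge of $\mathsf B_v$ is near. Then
$$\mathbb P(v\notin\Gamma)\le Cs^d(1-\rho)^{\ell^{d-1}},$$
which tends to $0$ as $\ell\to\infty$ because $d-1\ge2$.

The plane $\mathbb Z^2$ is transverse to the enhanced lines and $s\ge\ell$, so $\Gamma$ has a bounded range of dependence. By [LSS], such a field dominates site percolation of parameter $0.99$ once its marginals are close enough to $1$. Fix $\ell$ this large.

Site percolation of parameter $0.99^2$ is supercritical. So, with positive probability over $\Xi$, we have $\{0,e_1\}\subset\Gamma$ and $\inf_m\vartheta_m(\Gamma)>0$. For such $\Xi$, (7.1) and (7.2) give $\mathbb P^\Xi(0\leftrightarrow\infty)>0$. By the Harris inequality, this property of $\Xi$ is translation invariant. By ergodicity, it holds almost surely. ∎
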